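# On the stable existence of anti-self-dual metrics on spin four-manifolds

Claude

*Autonomous unpublished manuscript*

*Math. Subject Classification:* 53C25, 53C18, 57K40.

## 1. Introduction

This paper solves the problem below. Four-manifolds are smooth, connected and oriented, $kN$ is the connected sum of $k$ copies of $N$, and the $K3$ surface has its complex orientation. A metric is *anti-self-dual* (ASD from now on) if its self-dual Weyl tensor $W^+$ vanishes.

**Problem.** *Let $M$ be a closed four-manifold. Taubes [T] proved that $M\#k\overline{\mathbb{CP}}{}^2$ has an ASD metric for all large $k$.*

*(i) Does the same hold for $M\#kK3$, so that a spin manifold can be made ASD and remain spin?*

*(ii) Which closed four-manifolds $N$ can take the place of $\overline{\mathbb{CP}}{}^2$?*

Taubes' theorem is the main source of ASD manifolds with prescribed topology, but a manifold with a $\overline{\mathbb{CP}}{}^2$ summand is never spin. The signature formula
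$$12\pi^2\tau=\int|W^+|^2-|W^-|^2$$
shows that any substitute must have negative signature. This leaves $K3$ as the first spin candidate.

The gluing theory of Donaldson–Friedman [DF] and Floer [Fl], extended by LeBrun–Singer [LS] and Kovalev–Singer [KS], gives ASD metrics on connected sums of *unobstructed* ASD manifolds, namely those on which the linearization of $W^+$ is surjective. Question (i) falls outside this setting for two reasons. The manifold $M$ need not be ASD, and each hyperkähler $K3$ summand brings a five-dimensional obstruction space. Donaldson and Friedman removed these obstructions with projective planes, obtaining ASD metrics on $kK3\#n\overline{\mathbb{CP}}{}^2$ for $n\ge 2k+1$ (see also [K]). As far as we know, existence was open already for $K3\#K3$.

Our main result answers (i).

**Theorem 1.1.** *For every closed four-manifold $M$ there is $k_0$ such that $M\#kK3$ has an unobstructed ASD metric for all $k\ge k_0$.*

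Every finitely presented group is the fundamental group of a closed spin four-manifold, so we obtain the following.

**Corollary 1.2.** *Every finitely presented group is the fundamental group of a closed spin ASD four-manifold.*

The table lists the earlier existence results on $M\#kN$, for large $k$, of which we are aware.

| | $N=\overline{\mathbb{CP}}{}^2$ | $N$ unobstructed ASD, $\tau(N)\neq0$ | $N=K3$ |
|---|---|---|---|
| $M$ unobstructed ASD | Yes [DF], [Fl] | Yes [DF] | ? |
| $M$ arbitrary | Yes [T] | ? | ? |

The next two theorems settle the remaining entries, and together they imply Theorem 1.1. The first answers (ii) for unobstructed metrics. It contains Taubes' theorem, which is not used in the proof.

**Theorem 1.3.** *For a closed four-manifold $N$ the following are equivalent.*

*(a) For every closed four-manifold $M$, the manifold $M\#kN$ has an unobstructed ASD metric for all large $k$.*

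*(b) $\tau(N)\ne0$, and $jN$ has an unobstructed ASD metric for some $j\geq1$.*

**Theorem 1.4.** *For every $k\ge2$, the manifold $kK3$ has an unobstructed ASD metric.*

**Remark 1.5.** The conformal classes in Theorem 1.4 have negative Yamabe constant. Positive scalar curvature is excluded by Lichnerowicz' theorem, and zero scalar curvature by [LM, Proposition 1.1].

The proofs rest on points where the Weyl tensor vanishes transversally. Suppose a closed unobstructed ASD manifold $B$ has such a point, and send it to infinity. The linearized equation on the resulting asymptotically Euclidean space can then be solved with decay $|x|^{-5/2}$. Cutting off a solution produces an error of order $|x|^{-9/2}$, which is integrable at infinity in dimension four. We can therefore insert copies of $B$ along a net in a large rescaling of $M$ and add up the local inverses. Neither the Weyl tensor nor the cokernel of $M$ plays any role. We obtain such a $B$ from sixty copies of any unobstructed ASD manifold of nonzero signature. Finally, we find hyperkähler metrics on $K3$ with transversal zeros of the curvature and join them at these zeros, so that the moduli of each summand remove the obstructions of its neighbours.

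Several ingredients come from earlier work. The idea of inserting summands densely is Taubes'. Donaldson and Friedman found that the leading obstruction on one summand is the Weyl tensor of the other, and the analysis on long necks follows [Fl] and [KS]. We enlarge the domain of the linearized operator by singular solutions whose residues span its cokernel, as is done for constant scalar curvature Kähler metrics in [AP] and [ALM]. Zeros of the curvature on symmetric Kummer surfaces were found by Lye [L]. We need transversality as well, so we use a different construction.

## 2. Notations and preliminaries

We fix the Hölder exponent $\alpha=1/2$ and a cutoff function $\chi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. We identify $\mathbb R^4$ with the quaternions and write $\delta$ for its flat metric. Estimates written with $O(\cdot)$ include the corresponding scale-invariant Hölder bounds on derivatives.

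### 2.1. The anti-self-duality equation

Let $b$ be a smooth reference metric on $X$. Let $S$ be the bundle of trace-free symmetric endomorphisms of $TX$, and $E^\pm$ that of trace-free symmetric endomorphisms of $\Lambda^\pm$. Every conformal class contains exactly one metric $b^H=b(e^H\cdot,\cdot)$ with $H$ a section of $S$. The isometry $e^{H/2}$ carries $W^\pm(b^H)$ to a section $\mathcal W^\pm(H)$ of $E^\pm$. We write $\mathcal W=\mathcal W^+$ and
$$D_Hu=d\mathcal W(H)u,\qquad \ell_pu=\big(d\mathcal W^-(H)u\big)(p).$$

Replacing $b$ by $\phi^2b$ leaves the bundles and their norms unchanged and multiplies $\mathcal W^\pm$ by $\phi^{-2}$. On unit balls where $b$ has bounded geometry, $\mathcal W^\pm:C^{2,\alpha}\to C^{0,\alpha}$ is smooth, and its derivatives of every order are bounded on bounded sets. All our nonlinear estimates for $\mathcal W^\pm$ come from this fact.

Let $\mathcal K_HY$ be the derivative of $H$ under the flow of a vector field $Y$. If $H$ is smooth and $\mathcal W(H)=0$, the complex
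$$\Gamma(TX)\xrightarrow{\ \mathcal K_H\ }\Gamma(S)\xrightarrow{\ D_H\ }\Gamma(E^+)$$
is elliptic [KK]. Hence $D_HD_H^*$ is elliptic, and the second order operator $(D_H,\nabla\mathcal K_H^*)$ has injective symbol. On a closed manifold, $H$ is *unobstructed* if $D_H:C^{2,\alpha}\to C^{0,\alpha}$ is onto, or equivalently if $\ker D_H^*=0$.

For an ASD Einstein metric of scalar curvature $s$, the operator $DD^*$ is a positive multiple of $(\nabla^*\nabla+c_1s)(\nabla^*\nabla+c_2s)$ with $c_1,c_2>0$ [I]. Thus the round $S^4$ is unobstructed. On a hyperkähler $K3$ surface, $\ker D^*$ consists of the parallel sections of the flat trivial bundle $E^+$. Consequently, for any reference metric and any $p\in K3$,
$$\ker D_H^*\to E^+_p,\quad U\mapsto U(p),\quad\text{is an isomorphism.}\tag{2.1}$$

**Definition 2.1.** A point $p$ of a closed ASD manifold is a *regular zero* if $W^-(p)=0$ and $(D_H,\ell_p):C^{2,\alpha}\to C^{0,\alpha}\oplus E_p^-$ is onto.

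We will use two standard lemmas.

**Lemma 2.2.** *Let $F$ be a $C^1$ map between Banach spaces, defined on the closed ball of radius $\varrho$ about $z_0$. Let $L$ be a bounded linear map with a right inverse $P$ of norm at most $A$. Suppose that $\|dF-L\|\le 1/(2A)$ on the ball and that $\|F(z_0)\|\le\varrho/(2A)$. Then $F$ has a zero in the ball at which $dF$ is onto.*

*Proof.* The map $f\mapsto f-F(z_0+Pf)$ is a contraction of the ball of radius $\varrho/A$. Moreover $\|dF\circ P-1\|\le1/2$. ∎

**Lemma 2.3.** *An ASD conformal structure of class $C^{2,\alpha}$ is smooth in a smooth atlas which is $C^{3,\alpha}$-compatible with the given one.*

*Proof.* On a small ball choose a scalar-flat representative of class $C^{2,\alpha}$, and then harmonic coordinates, which are $C^{3,\alpha}$. The equations $W^+=0$ and $s=0$, together with the derivative of the harmonic coordinate condition, form a quasilinear second order system.

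Its symbol at $\zeta\ne0$ is injective. The first equation forces a null vector to have the form $\zeta\otimes v+v\otimes\zeta+c\,g$. The second then gives $c=0$, and the third gives $v=0$. Difference quotients and Schauder estimates show that the metric is smooth. The transition maps are conformal maps between smooth metrics, so they are smooth. ∎

This change of atlas preserves the diffeomorphism type and the surjectivity properties above. It therefore suffices to construct $C^{2,\alpha}$ solutions.

### 2.2. Quadratic terms and their inversions

Let $V$ and $V^+$ be the five-dimensional spaces of anti-self-dual and self-dual algebraic Weyl tensors on $\mathbb R^4$. For a Weyl tensor $\xi$ put
$$q_\xi(x)_{ij}=-\tfrac13\,\xi_{ikjl}x^kx^l .$$
This is the quadratic term, in normal coordinates, of a metric with curvature $\xi$ at the origin. It is trace-free and divergence-free, it satisfies $q_\xi(x)x=0$, and its linearized curvature is the constant tensor $\xi$.

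An *adapted chart* at a point $p$ of a smooth ASD manifold is an oriented chart onto $\{|x|<2\}$ in which the conformal class is that of $\delta^H$, with
$$H=q_\xi+O(|x|^3),\qquad \xi\in V .$$
Normal coordinates of a suitably scaled representative with $\mathrm{Ric}(p)=0$ are adapted, and $\xi=0$ exactly when $W^-(p)=0$. We always take $b=\delta$ in the adapted charts under consideration.

The map $x\mapsto x^{-1}$ is conformal and preserves orientation. Since $q_\xi(x)x=0$, it pulls the endomorphism $q_\xi$ back to
$$q^\vee_\xi(x)=|x|^{-4}q_{\bar\xi}(x),$$
where $\bar\xi$ is the pullback of $\xi$ by quaternionic conjugation.

**Lemma 2.4.** *There is an isomorphism $T:V\to V^+$ such that $D_0q_\xi^\vee=T(\xi)\,\delta_0$ as distributions on $\mathbb R^4$. Here $\delta_0$ is the Dirac mass.*

*Proof.* For $\xi\in V$ we have $D_0q_\xi=0$. By conformal invariance $D_0q_\xi^\vee$ is supported at the origin. It is homogeneous of degree $-4$, so it equals $T(\xi)\delta_0$ for some linear map $T$.

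The divergence of $q_\xi^\vee$ vanishes off the origin and has degree $-3$, so it vanishes as a distribution. If $T(\xi)=0$, ellipticity makes $q^\vee_\xi$ smooth at the origin, which forces $\xi=0$. ∎

### 2.3. Connected sums

Let $(X_v,H_v)$ be finitely many closed ASD manifolds, with marked points lying in disjoint adapted charts. Suppose that the marked points are paired, $p\leftrightarrow p'$, along the edges of a tree. We write $x,y$ for the charts at $p,p'$, and $H_p,H_{p'}$ for the conformal structures in these charts. We set $r=|x|$.

For small $t>0$, remove the balls $|x|\le t$ and $|y|\le t$, and identify the annuli $t<|x|<1$ and $t<|y|<1$ by $y=tx^{-1}$. The result $X_t$ is the connected sum of the $X_v$. Define $H_t=H_v$ off the necks, and on each neck put
$$H_t=\chi(|y|)\,H_p(x)+\chi(|x|)\,H_{p'}(y).\tag{2.2}$$

Let $X_v^*$ be the complement of the marked points. Rescale $b$ conformally, inside the charts only, so that it equals $r^{-2}\delta$ for $r\le1$. These cylindrical metrics agree on the necks and give $X_t$ uniformly bounded geometry. We use them as reference metrics on $X_v^*$ and $X_t$. If $f$ is a section of $E^+$ in this normalization, $\tilde f$ denotes the corresponding section for the original $b$. Near a marked point, $\tilde f=r^{-2}f$.

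On $X_v^*$ put $w=r^{1/2}$ where $r\le1$. On the necks of $X_t$ put $w=\max(|x|,|y|)^{1/2}$. Put $w=1$ elsewhere, so that $t^{1/4}\le w\le1$ on $X_t$. In both cases define
$$\|u\|_{C_w^{k,\alpha}}=\sup_z\,w(z)^{-1}\|u\|_{C^{k,\alpha}(B_1(z))}.$$

We fix cutoff functions $\theta_v,\beta_v$ on $X_t$ with uniformly bounded derivatives, equal to $1$ on the part of $X_v$ outside the necks. On a neck at $p\in X_v$ we require:

- $\theta_v=1$ for $r\ge2\sqrt t$ and $\theta_v=0$ for $r\le\sqrt t/2$, with $\sum_v\theta_v=1$;
- $\beta_v=1$ for $r\ge2t^{3/4}$ and $\beta_v=0$ for $r\le t^{3/4}$.

Both vanish beyond these necks.

## 3. Linear analysis

### 3.1. Linear analysis on the summands

We write $D_v$ and $\mathcal K_v$ for the operators of $(X_v,H_v)$. Adjoints are taken on the closed manifold $X_v$.

At a marked point, a vector field equal to $\frac12Ax$ near $p$ has $\mathcal K_vY(p)=A$, for any $A\in S_p$. Hence every smooth section of $S$ can be brought into $C^{2,\alpha}_w(X_v^*)$ by subtracting some $\mathcal K_vY$, with $Y$ supported in the charts. We call this a *gauge correction*. It does not change the image under $D_v$.

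**Proposition 3.1.** *Let $f\in C_w^{0,\alpha}(X_v^*)$ satisfy $\int_{X_v}\langle\tilde f,U\rangle=0$ for all $U\in\ker D_v^*$. Then $f=D_vu$ for some $u\in C_w^{2,\alpha}(X_v^*)$ which depends linearly and boundedly on $f$.*

*Proof.* Let $f$ have norm one, so that $\tilde f=O(r^{-3/2})$. Let $G$ be the Green operator of $D_vD_v^*$, and put $u_0=D_v^*G\tilde f$. Then $D_vu_0=\tilde f$ and $\mathcal K_v^*u_0=0$ on $X_v$.

The operator $D_v^*G$ is pseudodifferential of order $-2$. Its kernel is therefore $O(d^{-2})$, with gradient $O(d^{-3})$, where $d$ is the distance. Integrating against $r^{-3/2}$ gives $|u_0|\le C$ and $|\nabla u_0|\le Cr^{-1/2}$. Thus $u_0$ extends continuously to each marked point $p$, and $|u_0-u_0(p)|\le Cr^{1/2}$.

Subtract $\mathcal K_vY$ to remove the values $u_0(p)$. The resulting section satisfies
$$|u|\le Cr^{1/2},\qquad (D_v,\nabla\mathcal K_v^*)u=(\tilde f,O(1)).$$
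Schauder estimates on dyadic annuli finish the proof. ∎

On a $K3$ surface, the inverted quadratic terms account for the whole cokernel.

**Proposition 3.2.** *Let $X_v$ be a hyperkähler $K3$ surface whose curvature vanishes at the marked point $p$. For $\xi\in V$ put*
$$\sigma_p(\xi)=D_v\big(\chi(r)q^\vee_\xi\big)\quad\text{on }X_v^* .$$
*Then $\sigma_p(\xi)=O(r)$, and the map $(u,\xi)\mapsto D_vu+\sigma_p(\xi)$ from $C_w^{2,\alpha}\oplus V$ to $C_w^{0,\alpha}$ has a bounded right inverse.*

*Proof.* Work with the reference metric $b$. Since $H_p=O(r^3)$, the coefficients of order $2,1,0$ of $D_v-D_0$ are smooth and are $O(r^3),O(r^2),O(r)$ respectively. Hence $(D_v-D_0)q_\xi^\vee$ is, also as a distribution, a function of size $O(r^{-1})$. This proves the first claim.

By Lemma 2.4, the distribution $D_v(\chi q_\xi^\vee)$ on $X_v$ equals $\tilde\sigma_p(\xi)+T(\xi)\delta_p$. Therefore
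$$\int_{X_v}\langle\tilde\sigma_p(\xi),U\rangle=-\langle T(\xi),U(p)\rangle\qquad\text{for }U\in\ker D_v^* .$$
By (2.1) and Lemma 2.4 this pairing is perfect. Given $f$, there is thus a unique $\xi$ for which Proposition 3.1 applies to $f-\sigma_p(\xi)$. ∎

### 3.2. Linear analysis on connected sums

For each $v$, let $\sigma_v$ be a linear map from a finite-dimensional space $Z_v$ to smooth sections of $E^+$ over $X_v^*$ which are $O(r)$ at the marked points. Let $\ell_v$ be either the map to the zero space, or $\ell_o$ for a point $o\in X_v$ outside the charts. Define
$$L_v(u,z_v)=(D_vu+\sigma_vz_v,\ \ell_vu)\quad\text{on }X_v^*,$$
$$L_t(u,z)=\Big(D_{H_t}u+\sum_v\theta_v\,\sigma_vz_v,\ (\ell_vu)_v\Big)\quad\text{on }X_t .$$

**Proposition 3.3.** *Suppose that every $L_v$ has a bounded right inverse on the weighted spaces. Then, for small $t$, the operator $L_t$ has a right inverse bounded independently of $t$.*

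*Proof.* For $u\in C_w^{2,\alpha}(X_v^*)$, the norm of $\beta_vu$ on $X_t$ is at most $C\|u\|$. We claim that
$$\|D_{H_t}(\beta_vu)-\beta_vD_vu\|_{C_w^{0,\alpha}(X_t)}\le Ct^{1/4}\|u\| .\tag{3.1}$$
On the part of a neck in the support of $\beta_v$ we have $|y|\le t^{1/4}$. Hence $H_t-H_v=O(t^{1/2})$ there, by (2.2). The commutator $[D_v,\beta_v]u$ is supported where $r\asymp t^{3/4}$. In that region $u=O(t^{3/8}\|u\|)$, while the weight of $X_t$ is comparable to $t^{1/8}$. This proves (3.1).

Given $(f,\zeta)$ of norm one, solve $L_v(u_v,z_v)=(\theta_vf,\zeta_v)$ and put $u=\sum\beta_vu_v$. The pair $(u,z)$ is uniformly bounded, and $\ell_vu=\zeta_v$. Since $\beta_v\theta_v=\theta_v$, estimate (3.1) shows that the first component of $L_t(u,z)$ is
$$f+\sum_v(\theta_v-\beta_v)\sigma_vz_v+O(t^{1/4}).$$
The $v$-th term of the sum is supported where $r\le2\sqrt t$. It is therefore $O(t^{1/2})$ pointwise and $O(t^{1/4})$ in norm. A Neumann series completes the proof. ∎

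### 3.3. Linear analysis on the model

Let $(B,H_B)$ be a closed ASD manifold with a regular zero $p$, and let $z$ be an adapted chart at $p$. Put $B^*=B\setminus\{p\}$ and $x=z^{-1}$. Rescale the reference metric conformally so that it is Euclidean in $x$ near $\{|x|\ge1\}$. Then
$$H_B=O(|x|^{-3}).$$
We call the complement of $\{|x|>1\}$ the *core*. Put $\rho=1$ on the core and $\rho=|x|$ elsewhere.

Let $\|u\|_{k,\mu}$ be the supremum of $\rho^\mu$ times the scale-invariant $C^{k,\alpha}$ norm of $u$ on balls of radius $\rho/10$.

**Proposition 3.4.** *On $B^*$, the operator $D_{H_B}$ has a linear right inverse $P$ with*
$$\|Pf\|_{2,5/2}\le C\|f\|_{0,9/2}.$$

*Proof.* The section corresponding to $f$ on the closed manifold is $\tilde f=|z|^{-4}f=O(|z|^{1/2})$. Since $\alpha=1/2$, it lies in $C^{0,\alpha}(B)$ and vanishes at $p$.

Start from $D^*(DD^*)^{-1}\tilde f$, and subtract an element of a fixed subspace of $\ker D$ which $\ell_p$ maps isomorphically onto $E_p^-$. This gives $u\in C^{2,\alpha}(B)$, linear and bounded in $f$, with
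$$D_{H_B}u=\tilde f,\qquad \ell_pu=0 .$$

Let $u_2$ be the second order Taylor polynomial of $u$ at $p$. Because $H_B=O(|z|^3)$, both halves of the Euclidean linearized Weyl tensor of $u_2$ vanish. After adding a quadratic multiple of $\delta$ to $u_2$, its whole linearized curvature vanishes, so it is a Lie derivative of $\delta$. Thus $u_2=\mathcal K_0Y$ for a polynomial vector field $Y$ of degree at most three with $Y(0)=0$. We can choose $Y$ linear in $u_2$.

Now $\mathcal K_{H_B}(\chi Y)=u_2+O(|z|^3)$. Hence
$$Pf=u-\mathcal K_{H_B}(\chi Y)$$
is a $C^{2,1/2}$ solution with vanishing $2$-jet at $p$. In the coordinate $x$, this is the required estimate. ∎

## 4. Nonlinear analysis

### 4.1. Hyperkähler metrics with prescribed curvature at two points

**Proposition 4.1.** *There is a smooth family of hyperkähler metrics on $K3$, parametrized by $\xi=(\xi_-,\xi_+)$ near $0\in V\oplus V$, with the following property. There are two points $p_\pm$, with disjoint adapted charts independent of $\xi$, in which*
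$$H^\xi_{p_\pm}=q_{\xi_\pm}+O(r^3).$$
*The derivatives of the remainder with respect to $\xi$ are also $O(r^3)$.*

*Proof.* **Step 1: a local model.** For distinct points $a_1,\dots,a_4\in\mathbb R^3$, consider the Gibbons–Hawking metric [GH]
$$\Phi\,dz^2+\Phi^{-1}\vartheta^2,\qquad \Phi(z)=\sum_{i=1}^4\frac1{2|z-a_i|},\qquad d\vartheta=*d\Phi .$$
It is a hyperkähler ALE metric asymptotic to $\mathbb C^2/\mathbb Z_4$. Take $a=(a_i)$ near the vertices $a^0$ of a regular tetrahedron inscribed in the unit sphere. Let $\mathcal R(a)\in V$ be the curvature at a point $o$ over $z=0$, in the orthonormal frame given by the fibre and the coordinate axes. We claim that $\mathcal R(a^0)=0$ and that $d\mathcal R(a^0)$ is onto.

The curvature is a smooth $SO(3)$-equivariant function of $(\Phi,\nabla\Phi,\nabla^2\Phi)(0)$. At $a^0$, tetrahedral symmetry and harmonicity give $\nabla\Phi(0)=0$ and $\nabla^2\Phi(0)=0$. Hence $\mathcal R(a^0)=0$. By Schur's lemma, the differential of the curvature at this jet depends only on the variation of $\nabla^2\Phi(0)$, through a map which is either zero or an isomorphism.

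This map is not zero. The generator $Z$ of the circle action has $|Z|^2=1/\Phi$, and $\nabla Z=0$ wherever $\nabla\Phi=0$. At such points
$$\nabla^2(1/\Phi)(e,e)=-2\,\mathrm{Rm}(e,Z,e,Z).$$

Moving $a_i$ with velocity $v\perp a_i$ changes $\nabla^2\Phi(0)$ by a nonzero multiple of $a_i\otimes v+v\otimes a_i$. Moving it radially gives a nonzero multiple of $a_i\otimes a_i-\frac13I$. Since the $a_i$ span $\mathbb R^3$, these variations span all trace-free symmetric matrices. This proves the claim.

**Step 2: gluing with parameters.** We use the Kummer construction, formulated with triples of two-forms as in [D] and [Fo], and keep track of $a$.

Let $\mathcal O$ be the quotient of the torus $\mathbb C^2/\mathbb Z[i]^2$ by $(z_1,z_2)\mapsto(iz_1,-iz_2)$. It has four singular points of type $\mathbb Z_4$ and six of type $\mathbb Z_2$. At two of the former we use the models of Step 1, with independent parameters $a=(a_-,a_+)$. At the other points we use fixed Gibbons–Hawking spaces.

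Put each family of models on a fixed manifold, keeping $o$ fixed and centring the chart at infinity at the barycentre of the four points. The multipole expansion of $\Phi$ and radial integration show that the hyperkähler triple has the form $\omega^{\mathrm{flat}}+d\zeta$ at infinity, with $\zeta=O(r^{-3})$. The same bound holds for the derivatives of $\zeta$ in $a$.

Scale lengths in the models by a small factor $s$, and cut off the rescaled $\zeta$ at a fixed distance from the singular points of $\mathcal O$. This gives a closed triple $\omega=(\omega_1,\omega_2,\omega_3)$ on a closed manifold. Use the metric for which the $\omega_i$ are self-dual and $\mathrm{vol}=\frac16\sum\omega_i^2$. The triple is hyperkähler except on fixed annuli, where it differs from the flat triple by $O(s^4)$.

Let $\varphi$ be a function and $c$ a constant, both with values in the trace-free symmetric $3\times3$ matrices. Require $\varphi$ to vanish at a fixed point away from the singularities. Put
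$$\gamma_i=\sum_j\big(d*(d\varphi_{ij}\wedge\omega_j)+c_{ij}\omega_j\big),$$
and let $F(\varphi,c)$ be the trace-free part of the matrix
$$(\omega_i+\gamma_i)\wedge(\omega_j+\gamma_j)/\mathrm{vol}.$$
If $F=0$ and $\gamma$ is small, then $\omega+\gamma$ is a hyperkähler triple.

Let $\rho_s$ be a radius function comparable to $\max(s,r)$, where $r$ is the distance to the singular points. Measure $\varphi$ in $C^{6,\alpha}$ with decay $\rho_s^{-1}$, and $F$ in $C^{4,\alpha}$ with decay $\rho_s^{-3}$. On a hyperkähler manifold, the self-dual part of $d*(d\varphi_{ij}\wedge\omega_j)$ is $\frac12(\Delta\varphi_{ij})\omega_j$. Setting $L(\varphi,c)=2\Delta\varphi+4c$, we therefore have
$$\|F(0)\|\le Cs^4,\qquad\|dF(0)-L\|\le Cs^4,\qquad\|d^2F\|\le Cs^{-3}.$$

The isomorphism $L$ has an inverse bounded uniformly in $s$ and $a$. Indeed, integration bounds $c$ in terms of $L(\varphi,c)$. If the bound for $\varphi$ failed, there would be a sequence with $s\to0$, $\|\varphi\|=1$ and $\|\Delta\varphi\|\to0$. By Schauder estimates, $\sup\rho_s|\varphi|$ stays bounded away from zero. Rescaling at a maximum point would give a nonzero harmonic function of size $O(r^{-1})$ on one of three spaces: an ALE model, a punctured flat cone, or the regular part of $\mathcal O$. The first case contradicts the maximum principle. In the other two the singularities are removable, so the function is constant. It then vanishes by decay or by our normalization.

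Lemma 2.2 now gives a zero of $F$ of norm $O(s^4)$. It is smooth by elliptic regularity, and it depends smoothly on $a$ because $dF$ is invertible. The $a$-derivatives of the coefficients of $F$ are uniformly bounded in scale-invariant norms, and $\partial_aF(0)=O(s^4)$. Thus $\partial_aF=O(s^4)$ at the zero, and the $a$-derivative of the zero is also $O(s^4)$. It follows that $\gamma$ and $\partial_a\gamma$ are $O(s^4\rho_s^{-3})=O(s)$ relative to $\omega$.

**Step 3: conclusion.** As $s\to0$, the rescaled curvatures at the two points $o$ converge in $C^1$, as functions of $a$, to $(\mathcal R(a_-),\mathcal R(a_+))$. By Step 1 and Lemma 2.2, for a fixed small $s$ they have a common zero at which the differential is onto. The closed hyperkähler manifold is not flat, so it is a $K3$ surface.

Scale the metrics by a constant so that the two points have disjoint normal balls of radius $3$. Restrict $a$ to a ten-dimensional slice parametrized by the two curvatures. Finally, pull back by a family of diffeomorphisms which makes the normal coordinates independent of the parameter. ∎

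### 4.2. Connected sums of K3 surfaces

*Proof of Theorem 1.4.* Take $k$ copies $X_1,\dots,X_k$ of the family in Proposition 4.1. Pair $p_+\in X_v$ with $p_-\in X_{v+1}$. The two remaining points are left unmarked, with parameter $0$. At each marked point put
$$\xi_p=t^{1/2}\eta_p,\qquad|\eta|\le1 ,$$
and let $H_t^\xi$ be given by (2.2).

For $p\in X_v$, let $\sigma_p$ be the map of Proposition 3.2 for the metric with $\xi=0$. Put
$$\sigma_v(\eta)=\sum_{p\in X_v}\sigma_p(\eta_{p'}).$$
Each parameter occurs in exactly one $\sigma_v$, and each summand has a marked point because $k\ge2$. By Propositions 3.2 and 3.3, the operator
$$L_t(u,\eta)=D_{H^0_t}u+\sum_v\theta_v\sigma_v(\eta)$$
has a uniformly bounded right inverse.

We claim that on the part $r\ge\sqrt t/2$ of the neck at $p$,
$$\mathcal W(H_t^\xi)=t^{5/2}\sigma_p(\eta_{p'})+O(t^3),\tag{4.1}$$
and that the $\eta$-derivative of the remainder is also $O(t^3)$.

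In this region $H^\xi_t=H_p^\xi+h$, where $h=\chi(r)H^\xi_{p'}(y)$. Proposition 4.1 gives
$$H_p^0=O(r^3),\qquad H_p^\xi-H_p^0=O(t^{1/2}r^2),\qquad h=t^{5/2}\chi\,q^\vee_{\eta_{p'}}+O(t^3r^{-3}).\tag{4.2}$$
The error terms obey the same bounds after differentiation in $\eta$. In particular $H_p^\xi=O(r^3)$ and $h=O(t^{5/2}r^{-2})=O(t^{3/2})$.

For $r\ge1/8$, the claim follows by expanding $\mathcal W$ about the exact solution $H_p^\xi$.

For $r\le1/4$, all three of $0$, $H_p^\xi$ and $h$ solve $\mathcal W=0$. Put
$$\mathcal B_{H,h}=\int_0^1\!\!\int_0^1d^2\mathcal W(\mu H+\nu h)\,d\mu\,d\nu .$$
Using also $D_0q^\vee_{\eta_{p'}}=0$, we obtain
$$\mathcal W(H_p^\xi+h)=\mathcal B_{H_p^\xi,h}(H_p^\xi,h),\qquad \sigma_p(\eta_{p'})=\mathcal B_{H_p^0,0}\big(H_p^0,q^\vee_{\eta_{p'}}\big).$$
We compare these using (4.2).

- Replacing the first argument $H_p^\xi$ by $H_p^0$ costs $O(t^{1/2}r^2\cdot t^{5/2}r^{-2})$.
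- Replacing the second argument $h$ by $t^{5/2}q^\vee_{\eta_{p'}}$ then costs $O(r^3\cdot t^3r^{-3})$.
- Replacing $\mathcal B_{H_p^\xi,h}$ by $\mathcal B_{H_p^0,0}$ costs $O(t^{1/2}\cdot r^3\cdot t^{5/2}r^{-2})$.

Each error is $O(t^3)$, and so is its $\eta$-derivative by the product rule. This proves (4.1).

Multiply (4.1) by $\theta_v$ and sum. Since $w\ge t^{1/4}$,
$$t^{-5/2}\mathcal W(H_t^\xi)=\sum_v\theta_v\sigma_v(\eta)+O(t^{1/4})$$
in $C^{0,\alpha}_w(X_t)$, together with one $\eta$-derivative. Now define
$$F_t(u,\eta)=t^{-5/2}\,\mathcal W(H_t^\xi+t^{5/2}u)=t^{-5/2}\mathcal W(H_t^\xi)+\int_0^1D_{H_t^\xi+\mu t^{5/2}u}\,u\;d\mu .$$
Both $H_t^\xi-H_t^0$ and $\partial_\eta H_t^\xi$ are $O(t^{1/2})$ in the unweighted norm, and $w\le1$. Hence $\|F_t(0)\|=O(t^{1/4})$, and $\|dF_t-L_t\|=O(t^{1/4})$ on the unit ball.

For small $t$, Lemma 2.2 gives a zero of $F_t$ at which $dF_t$ is onto. The corresponding structure $H=H_t^\xi+t^{5/2}u$ is ASD. By the chain rule, the image of $dF_t$ lies in that of $D_H$, so $H$ is unobstructed. ∎

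### 4.3. Producing a regular zero

**Proposition 4.2.** *If $N$ has an unobstructed ASD metric which is not conformally flat, then $60N$ has an ASD metric with a regular zero.*

*Proof.* Choose an adapted chart on $N$ with quadratic term $q_\xi$, where $\xi\ne0$. The icosahedral group in $SO(\Lambda^-)$ acts irreducibly on $V$. The sixty images $\xi_1,\dots,\xi_{60}$ of $\xi$ under its elements therefore satisfy
$$\sum_j\xi_j=0,\qquad\operatorname{span}\{\xi_j\}=V.\tag{4.3}$$
Take sixty copies of $N$, rotating the $j$-th chart so that its quadratic term is $q_{\xi_j}$. For $\lambda_j$ near $1$, pull back the $j$-th structure by a diffeomorphism, depending smoothly on $\lambda_j$, which equals $y\mapsto\sqrt{\lambda_j}\,y$ on $|y|\le1$. Its quadratic term becomes $\lambda_jq_{\xi_j}$.

Attach these copies to $S^4=\mathbb R^4\cup\{\infty\}$ at the points $x_j=10j$, using the charts $x-x_j$. On $S^4$ take $H=0$, with a conformally flat reference metric which is Euclidean in these charts and in the chart $x^{-1}$ near $\infty$. Let $H_t^\lambda$ be given by (2.2). It is ASD except on the annuli $1/4\le|x-x_j|\le1/2$, and
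$$t^{-2}\mathcal W(H_t^\lambda)=\sum_j\lambda_j\sigma_j+O(t),\qquad\sigma_j=D_0\big((\chi q^\vee_{\xi_j})(x-x_j)\big).\tag{4.4}$$
This holds together with one $\lambda$-derivative. On the punctured sphere, $\sigma_j$ is supported in the $j$-th annulus.

Consider $u_j=((1-\chi)q^\vee_{\xi_j})(x-x_j)$. Near $\infty$ it equals $q_{\xi_j}$ in the conformal chart $(x-x_j)^{-1}$, which agrees with the chart $x^{-1}$ to first order. Hence $u_j$ is smooth on $S^4$, and
$$D_0u_j+\sigma_j=0,\qquad\ell_\infty u_j=\xi_j .\tag{4.5}$$
After a gauge correction we may assume that $u_j\in C_w^{2,\alpha}$.

The sphere is unobstructed. By Proposition 3.1, (4.3) and (4.5), the operator
$$(u,\dot\lambda)\mapsto\Big(D_0u+\sum_j\dot\lambda_j\sigma_j,\ \ell_\infty u\Big)$$
has a bounded right inverse on the punctured sphere. On the copies of $N$, the operator $D$ has one by Proposition 3.1. Thus the operator $L_t$ of Proposition 3.3, formed at $\lambda=\mathbf 1$, has a uniformly bounded right inverse.

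Put
$$F_t(u,\lambda)=t^{-2}\Big(\mathcal W(H^\lambda_t+t^2u),\ \mathcal W^-(H_t^\lambda+t^2u)(\infty)\Big),\qquad z_0=\Big(\beta\sum_ju_j,\ \mathbf 1\Big),$$
where $\beta$ is the cutoff of the sphere. Equations (3.1) and (4.3)–(4.5) give $\|F_t(z_0)\|=O(t^{1/4})$.

The section $\partial_\lambda H_t^\lambda$ is uniformly bounded, and it is $O(t^{1/2})$ on the support of $\beta$. Together with (4.4), this gives
$$\|dF_t-L_t\|\le C(\varrho+t^{1/2})$$
on the ball of radius $\varrho$ about $z_0$. Choose $\varrho$ small, and then $t$ small. Lemma 2.2 gives a zero of $F_t$ at which $dF_t$ is onto. The resulting structure is ASD with $W^-(\infty)=0$, and the chain rule shows that $(D,\ell_\infty)$ is onto. ∎

## 5. Gluing along a net

### 5.1. The general case

**Theorem 5.1.** *Let $B$ be a closed ASD manifold with a regular zero, and let $M$ be any closed four-manifold. Then $M\#nB$ has an unobstructed ASD metric for all large $n$.*

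*Proof.* We will choose $\kappa\ge10$, then $R\ge100$, then $\varepsilon>0$. Constants denoted by $C$ are independent of these choices and of $n$.

**The net.** Fix a metric on $M$, and scale it so that its volume is $2n$ times that of a Euclidean ball of radius $R$. For fixed $\kappa$ and $R$, its balls of radius $4\kappa R$ become uniformly Euclidean as $n\to\infty$.

For large $n$, a maximal $8R$-separated set has fewer than $n$ points, by volume comparison. Any maximal $R$-separated set containing it has more than $n$ points. Choose an intermediate set $\{p_1,\dots,p_n\}$. It is $R$-separated, and every point of $M$ is within distance $8R$ of it.

Let $x_i$ be oriented normal coordinates on the ball of radius $4\kappa R$ about $p_i$. Modify the metric inside the balls $|x_i|\le R/3$ to obtain a metric $b$ equal to $\delta$ for $|x_i|\le R/4$. For large $n$ we have, throughout every chart,
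$$\sum_{m=0}^4R^m|\partial^m(b-\delta)|\le\varepsilon .\tag{5.1}$$
Each point lies in at most $C\kappa^4$ of the balls $|x_i|\le3\kappa R$.

**The approximate solution.** Replace each ball $|x_i|<1$ by the core of $B^*$. This produces $X=M\#nB$ together with a reference metric.

Let $\Omega_i$ be the union of the $i$-th core and $\{1\le|x_i|\le R/4\}$. We identify it with $\{\rho\le R/4\}\subset B^*$. Extend $\rho$ by the constant $R/4$ outside the sets $\Omega_i$, and define the norms $\|\cdot\|_{k,\mu}$ on $X$ as in Section 3.3.

Let $\psi(s)=\chi(s/4)$, so that $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Cutoffs built from $|x_i|$ are extended as constants over the $i$-th core. Put
$$H=\psi(8|x_i|/R)\,H_B\ \text{ on }\Omega_i,\qquad H=0\ \text{ elsewhere}.$$
Then $\mathcal W(H)=0$ where $\rho\le R/8$. Elsewhere it is $O(R^{-5}+\varepsilon R^{-2})$. Thus
$$\|\mathcal W(H)\|_{0,9/2}\le C(R^{-1/2}+\varepsilon R^{5/2}).\tag{5.2}$$
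The geometry is uniformly bounded at scale $\rho$, and $\rho\ge1$. Hence, for $\|u\|_{2,5/2}\le1$,
$$\|(D_{H+u}-D_H)u'\|_{0,9/2}\le C\|u\|_{2,5/2}\|u'\|_{2,5/2}.\tag{5.3}$$

**The right inverse.** Choose a partition of unity $\{\theta_i\}$ on $X$ whose $m$-th derivatives are $O(R^{-m})$. We take $\theta_i=1$ on $\Omega_i$, with support in $\Omega_i\cup\{|x_i|\le10R\}$. Put
$$\beta_i=\psi\Big(\frac{|x_i|}{\kappa R}\Big)\prod_{j\ne i}\big(1-\psi(|x_j|)\big).$$
Then $\beta_i\theta_i=\theta_i$, and $\beta_i$ vanishes on all cores except the $i$-th.

The chart $x_i$ identifies the support of $\beta_i$ with a subset of $B^*$. We identify the bundles there by the positive square root of $b$ relative to $\delta$. On $\Omega_i$ this is the identity.

Let $\|f\|_{0,9/2}\le1$. On the support of $\theta_i$, the radius functions of $X$ and $B^*$ are uniformly comparable. Hence $\theta_if$ has norm at most $C$ on $B^*$. With $P$ from Proposition 3.4, put
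$$u_i=P(\theta_if),\qquad Qf=\sum_i\beta_iu_i .$$
Off the $i$-th core, $u_i=O(|x_i|^{-5/2})$. On the support of $\beta_i$ outside $\Omega_i$, this is $O(R^{-5/2})$. It follows that $\|Qf\|_{2,5/2}\le C\kappa^4$.

We now estimate $D_H(\beta_iu_i)-\theta_if$. It vanishes on the $i$-th core and for $|x_i|\le R/8$. Elsewhere on the support of $\beta_i$ we have $u_i=O(R^{-5/2})$, and there are three contributions.

1. *The outer cutoff.* Its commutator is supported where $\kappa R\le|x_i|\le2\kappa R$, and has size $O((\kappa R)^{-9/2})$. Since $\rho\le R$, its norm is $O(\kappa^{-9/2})$.

2. *The cutoffs at the other cores.* These commutators are supported where $1\le\rho\le2$. Their norm is $O(R^{-5/2})$.

3. *The difference between the operators of $X$ and $B^*$.* By (5.1) and the bound $H_B=O(|x|^{-3})$, their coefficients at scale $\rho$ differ by $O(\rho^{-3}+\varepsilon)$. The resulting term is $O\big(\rho^{-2}(\rho^{-3}+\varepsilon)R^{-5/2}\big)$. Its norm is $O(R^{-5/2}+\varepsilon)$.

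At most $C\kappa^4$ indices contribute near any point. Therefore
$$\|D_HQ-1\|\le C\kappa^{-1/2}+C\kappa^4(R^{-5/2}+\varepsilon).$$
Fix $\kappa$ so that the first term is at most $1/4$. For all large $R$ and small $\varepsilon$, the second term is also at most $1/4$. Then $D_H$ has a right inverse of norm at most $A=C\kappa^4$, independently of $R$, $\varepsilon$ and $n$.

**The correction term.** By (5.3), there is $\varrho>0$, depending only on $A$ and $C$, such that $\|D_{H+u}-D_H\|\le1/(2A)$ whenever $\|u\|_{2,5/2}\le\varrho$. Choose $R$, and then $\varepsilon$, so that the right side of (5.2) is at most $\varrho/(2A)$. These choices are admissible for every sufficiently large $n$. Lemma 2.2, applied to $u\mapsto\mathcal W(H+u)$, gives an ASD structure on $X$ with surjective linearization. ∎

*Proof of Theorem 1.3.* Assume (a). Taking $M=N$ shows that some $jN$ has an unobstructed ASD metric. Taking $M=\mathbb{CP}^2$ gives $1+k\tau(N)\le0$ for large $k$, so $\tau(N)\ne0$.

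Assume (b). The metric on $jN$ is not conformally flat, by the signature formula. By Proposition 4.2, the manifold $B=60jN$ has an ASD metric with a regular zero. Apply Theorem 5.1 to each of the finitely many manifolds $M\#iN$ with $0\le i<60j$. This gives (a). ∎

### 5.2. The spin case

*Proof of Theorem 1.1.* We have $\tau(K3)=-16$, and $K3\#K3$ has an unobstructed ASD metric by Theorem 1.4. Thus $N=K3$ satisfies condition (b) of Theorem 1.3. ∎
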